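\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lec}{\lesssim}

\title[Infinite cascades from small data]{Infinite cascades from small data for the periodic mass critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic NLS on $\T^2$.
Colliander, Keel, Staffilani, Takaoka and Tao (2010) found small data whose $H^s$ norm reaches any prescribed finite size, and X.~Chen (2026) found an orbit which is unbounded in $H^s$.
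We show for $1<s<2$ that there are arbitrarily small data in $H^s$ whose solutions satisfy $\|u(t)\|_{H^s}\to\infty$ as $t\to\infty$.
More generally, such data accumulate in $H^s$ at every function whose Fourier support lies on a line.
This covers all plane waves and all finite-gap tori, with no smallness or arithmetic condition.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the long-time behavior of the defocusing mass critical equation in two dimensions:
\begin{equation}\label{NLS}
i\p_tu+\Delta u=|u|^2u,\qquad u(0)=u_0\in H^s(\T^2).
\end{equation}
Here $\T=\R/2\pi\Z$, and all tori carry the normalized measure.

Bourgain~\cite{B93} proved that \eqref{NLS} is globally well-posed for $s\ge1$.
The conservation laws bound the $H^1$ norm, and he asked in \cite{B00} whether a higher norm can be unbounded.
Two results in this direction are the following.

\begin{thm}[Colliander et al.~\cite{CKSTT}, Chen~\cite{C}]\label{thm:known}
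Let $s>1$.

{\rm(i)} For any $\delta,R>0$ there is a solution with $\|u_0\|_{H^s}<\delta$ and $\sup_t\|u(t)\|_{H^s}>R$.

{\rm(ii)} There is $u_0\in H^s(\T^2)$ whose solution is unbounded in $H^s$.
\end{thm}

The solution in (i) depends on $R$, while the statement (ii) does not control the size or the position of $u_0$.
To our knowledge, it has remained open whether a single small solution can be unbounded.

Finite growth as in (i) has also been obtained near nonzero solutions, for $0<s<1$.
Hani~\cite{H} treated plane waves.
Guardia, Hani, Haus, Maspero and Procesi~\cite{GHHMP} treated small finite-gap tori with Diophantine frequencies, and they expected the same instability for $s>1$.
Stability over long finite times is studied in \cite{FGL,MP}.
We prove that infinite growth occurs near all of these objects.

\begin{thm}\label{thm:main}
Let $1<s<2$, and suppose that the Fourier support of $\phi\in H^s(\T^2)$ is contained in a straight line.
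Then, for any $\delta>0$, there is $u_0\in H^s(\T^2)$ with $\|u_0-\phi\|_{H^s}<\delta$ such that the solution of \eqref{NLS} satisfies
\[ \lim_{t\to\infty}\|u(t)\|_{H^s}=\infty. \]
\end{thm}

Taking $\phi=0$, we obtain the following.

\begin{cor}
Let $1<s<2$.
Every neighborhood of the origin in $H^s(\T^2)$ contains a datum whose solution tends to infinity in $H^s$.
\end{cor}

We obtain no rate of growth, and the case $s\ge2$ is not covered.

The mechanism is the family of resonant rectangles with one vertex at the origin, that is, of pairs $\xi\perp\xi'$.
Kishimoto~\cite{K} counted these pairs to show that the flow map is not smooth in $L^2$, even for small data.
We follow their dynamics when the vertex at the origin is occupied by a background solution.
Call $\{\xi,\xi',\xi+\xi'\}$ a \emph{triad} if $\xi,\xi'\ne0$ and $\xi\cdot\xi'=0$.
The dynamics is described by the quadratic system
\begin{equation}\label{3W}
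\frac{da_\xi}{d\tau}=\sum_{\substack{\{\xi',\xi''\}:\ \xi'\perp\xi''\\ \xi'+\xi''=\xi}}a_{\xi'}a_{\xi''}-\sum_{\xi'\perp\xi}a_{\xi'}a_{\xi+\xi'},
\end{equation}
where all indices lie in $\Z^2\setminus\{0\}$ and the first sum is over unordered pairs.
Put $|a|_s^2:=\sum|\xi|^{2s}|a_\xi|^2$.

\begin{thm}\label{thm:3W}
Let $1<s<2$ and $\delta>0$.
There are a finite set $\Lambda\subset\Z^2$ and a real solution $a$ of \eqref{3W} on $[0,\infty)$, supported in $\Lambda$, with the following properties, where $Z:=\{K\mid(K,0)\in\Lambda\}$.
\begin{enumerate}
\item[(i)] A triad with two members in $\Lambda$ is contained in $\Lambda$.
\item[(ii)] If $\xi\in\Lambda$, then $\xi_1\ne0$ and $-\xi\notin\Lambda$. If $K,K'\in Z$ are distinct, then $K'(K-K')$ is not a square.
\item[(iii)] $a(\tau)$ converges exponentially to a limit $a^\infty$ whose support is exactly $Z\times\{0\}$.
\item[(iv)] $|a(0)|_s\le\delta$, $|a^\infty|_s=1$, and $\sup_\tau|a(\tau)|_s$ is bounded by an absolute constant.
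\end{enumerate}
\end{thm}

Waves of frequency $N$ and amplitude $\e\sim N^{-s}$ interact through \eqref{3W} at rate $\e$, instead of the usual rate $\e^2$.
The background shifts their time frequencies by $O(N^{-2})$.
This shift is the reason for the restriction $s<1$ in \cite{GHHMP}, and for $s<2$ here.

Two more ingredients are needed.
First, the background must contain a harmonic which is exactly resonant with the high frequencies.
We show that this holds for a dense set of one dimensional solutions.
Secondly, we arrange that each cascade converges as $t\to\infty$ to another one dimensional solution, so that the construction can be repeated.

Several ideas are borrowed.
Generations indexed by a binary cube come from \cite{CKSTT}, and the plan of accumulating finite instabilities comes from \cite{H}.
The use of Birkhoff coordinates on a sublattice follows \cite{MP,GHHMP}.
Solving backward from infinite time goes back at least to \cite{M}.

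We prove Theorem~\ref{thm:3W} in Section~\ref{sec:3W} and construct the backgrounds in Section~\ref{sec:1d}.
Section~\ref{sec:lin} treats the linearized equation, and Section~\ref{sec:one} realizes one cascade in \eqref{NLS}.
The last section completes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:3W}}\label{sec:3W}

We call $\R\times\{0\}$ the axis.
Fix a large $J$.
We define generations $\{\xi^j_w\mid w\in\{0,1\}^J\}$, $0\le j\le J$, starting from $\xi^0_w=(K_w,0)$.

At step $j\ge1$ we attach a \emph{block} to each pair $w,w'$ differing only in the $j$-th coordinate.
Its parents are $\pi_1=\xi^{j-1}_w$ and $\pi_2=\xi^{j-1}_{w'}$.
The block has its own angle $\varphi$.
Let $P$ be the orthogonal projection onto $(\cos\varphi,\sin\varphi)$, and put
\[ p_i=P\pi_i,\quad q_i=(1-P)\pi_i\quad(i=1,2),\qquad \xi^j_w=p_1+q_2,\quad \xi^j_{w'}=p_2+q_1. \]
If $j\ge2$, we also define $p_3,p_4\in\operatorname{ran}P$ and $q_3,q_4\in\ker P$ by requiring $p_i+q_{i+2}$ and $p_{i+2}+q_i$ to lie on the axis.
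For $\pi_i=(x,y)$ these points are
\begin{equation}\label{axis}
p_i+q_{i+2}=(x+y\tan\varphi,0),\qquad p_{i+2}+q_i=(x-y\cot\varphi,0).
\end{equation}
The block consists of all the points $p_i$, $q_l$, $p_i+q_l$.
Those involving an index $3$ or $4$ are called \emph{auxiliary}.
Let $\Lambda$ be the union of the blocks.
Its points are rational functions over $\mathbb Q$ of the parameters $K_w$ and $\tan\varphi$.

\begin{lem}\label{lem:generic}
For a dense set of rational parameters, the following hold.
The points constructed above are distinct.
Only generation $0$ and the points \eqref{axis} lie on the axis.
Any triad with two members in $\Lambda$ is a triad $\{p_i,q_l,p_i+q_l\}$ of a block.
Property {\rm(ii)} holds, with squares understood in $\mathbb Q$.
\end{lem}

\begin{proof}
Two distinct nonzero points $\xi,\xi'$ lie in a common triad exactly when the triangle $0\xi\xi'$ has a right angle.
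We check that no unwanted relation holds identically in the parameters.

Consider first a single block.
Its parents depend on disjoint sets of parameters.
For $j\ge2$ each parent fills an open set, since it is homogeneous in the $K_w$ and moves on a circle when the preceding angle varies.
Hence $\tan\varphi$ and the abscissas $K_1,\dots,K_k$ of the designated axis points ($k=2$ for $j=1$, and $k=4$ otherwise) are algebraically independent.
Put $K_0=0$.
In the rotated frame, the block together with the origin is the grid $\{(K_i\cos\varphi,-K_l\sin\varphi)\}$.
A right angle in this grid means
\[ (K_{i'}-K_i)(K_{i''}-K_i)+\tan^2\varphi\,(K_{l'}-K_l)(K_{l''}-K_l)=0. \]
This is an identity only if the two legs are parallel to the frame, which gives the listed triads.
The remaining relations within a block, or within generation $0$, are plainly not identities.
In particular $\xi_1\not\equiv0$ for every point.

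Next, let $\xi$ be created in a block $B$, and let $\xi'\notin B$ be created no later than $\xi$.
Vary only the angle of $B$.
Then $\xi'$ is fixed and $\xi$ moves, so $\xi\not\equiv\pm\xi'$.
A persistent right angle would confine $\xi$ to a line orthogonal to $\xi'$, or to the circle with diameter $[0,\xi']$.
If $\xi$ is not auxiliary, it moves on the circle with diameter $[0,\pi_1]$, $[0,\pi_2]$ or $[\pi_1,\pi_2]$.
None of these is the circle just mentioned, since $\xi'\ne\pi_i$ and $\pi_1\cdot\pi_2\ne0$.
If $\xi$ is auxiliary, then by \eqref{axis} $|\xi_1|\to\infty$ with $\xi_2$ bounded as $\varphi\to0$ or $\varphi\to\pi/2$.
The line would have to be horizontal, contrary to $\xi'_1\ne0$.

Finally, let $K,K'$ be the abscissas of two different axis points.
Either they are algebraically independent, or one of them takes both signs by \eqref{axis} while the other stays fixed.
Thus $K'(K-K')$ takes negative values and is not the square of a rational function.
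By Hilbert's irreducibility theorem \cite[Chapter~9]{L}, the rational points at which finitely many non-squares remain non-squares and finitely many nonzero functions remain nonzero are dense in the real topology.
\end{proof}

Consider the degenerate configuration in which $K_{(0,\dots,0)}=1$, the other $K_w$ vanish, and each frame makes the angle $\pi/4$ with its nonzero parent, if there is one.
Generation $j$ then has $2^j$ points of length $2^{-j/2}$, and the others are zero.
The non-auxiliary points depend continuously on the $K_w$ and the angles.
We may therefore choose parameters as in Lemma~\ref{lem:generic} such that these points have length at most $2$ and
\begin{equation}\label{sizes}
\sum_w|\xi^0_w|^2\le2,\qquad \sum_w|\xi^0_w|^{2s}\ge\frac12,\qquad \sum_w|\xi^J_w|^{2s}\le2\cdot2^{-J(s-1)}.
\end{equation}

We now solve \eqref{3W} in the reversed time $\sigma=-\tau$.
Let $r>0$ be small.
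In each block of step $j$ we put $(a_{p_i})_i=(a_{q_i})_i=(\alpha_j,-\alpha_j,\beta_j,-\beta_j)$ and
\[ (a_{p_i+q_l})_{i,l}=\frac12\begin{pmatrix}2x_{j-1}&2x_j&r+\zeta_j&r-\zeta_j\\ 2x_j&2x_{j-1}&r-\zeta_j&r+\zeta_j\\ r+\zeta_j&r-\zeta_j&\eta_j&-\eta_j\\ r-\zeta_j&r+\zeta_j&-\eta_j&\eta_j\end{pmatrix}, \]
keeping only the indices $1,2$ when $j=1$.
By Lemma~\ref{lem:generic}, \eqref{3W} reduces to
\begin{gather*}
x_j'=\alpha_j^2-\alpha_{j+1}^2,\qquad \alpha_j'=(x_{j-1}-x_j)\alpha_j+\zeta_j\beta_j,\\
\beta_j'=\zeta_j\alpha_j+\eta_j\beta_j,\qquad \zeta_j'=-2\alpha_j\beta_j,\qquad \eta_j'=-2\beta_j^2,
\end{gather*}
with $\alpha_0=\alpha_{J+1}=\beta_1=\zeta_1=\eta_1=0$.\footnote{Without the auxiliary variables this is the Toda lattice, and what follows is a form of its sorting property \cite{Mo}. The auxiliary points supply the seeds $\alpha_j$ from the axis.}
The quantities
\begin{equation}\label{cons}
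2\beta_j^2+\zeta_j^2+\eta_j^2,\qquad \sum_j\big(x_j^2+\alpha_j^2+\tfrac12\zeta_j^2\big)
\end{equation}
are conserved.

Let $a^\infty$ be the equilibrium with $x_0=1$, $\zeta_j=r$ for $j\ge2$, and all other variables zero.
Its support is $Z\times\{0\}$.
Its positive eigenvalues are $1$, in the direction $\alpha_1$, and $r$, in the directions $\alpha_j=\beta_j$.
Let $W_j$ be its strong unstable manifold in the invariant subsystem where the variables with index greater than $j$ stay at rest.
Then $\dim W_j=j$ and $W_{j-1}\subset W_j$.

\begin{lem}\label{lem:sort}
For $1\le j\le J$ we have $\sup_{W_j}x_j\ge1$.
\end{lem}

\begin{proof}
On $W_1$ we have $x_1'=2x_1(1-x_1)$, which settles $j=1$.
Let $j\ge2$ and $0<\kappa<1/4$, and take a point of $W_{j-1}$ with $x_{j-1}>1-\kappa$.
Start at $\sigma=0$ from a nearby point of $W_j\setminus W_{j-1}$, and drop the index $j$.
Then $(\alpha,\beta)$ never vanishes.
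The functions $x$ and $F:=x_{j-1}+x$ are nondecreasing and vanish at $-\infty$.
Also $F(0)>1-\kappa$, and $\iota:=x(0)>0$ is as small as we wish.
We have
\begin{equation}\label{ident}
\alpha^2+\tfrac12(\zeta^2-r^2)=2\int_{-\infty}^\sigma(F-2x)x'.
\end{equation}
Since $\zeta^2\le r^2$, this gives $x'\ge2(1-\kappa)(x-\iota)-2x^2$ for $\sigma\ge0$.
For small $\iota$ the right side is positive on $2\iota\le x\le1-2\kappa$.
So $x$ reaches $1-2\kappa$ unless $x\le2\iota$ for all time.

In the latter case $\int\alpha^2\le2\iota$.
As $\alpha'$ is bounded, $\alpha$ is uniformly small, and \eqref{ident} shows that $\zeta$ stays positive.
The identity
\[ (\alpha\beta)'=\zeta(\alpha^2+\beta^2)+(F-2x+\eta)\alpha\beta \]
shows that $\alpha\beta>0$ near $-\infty$, and then for all $\sigma$.
Hence $(\alpha^2)'\ge\alpha^2>0$ for $\sigma\ge0$, which contradicts \eqref{cons}.
\end{proof}

Choose $a(0)\in W_J$ with $x_J>1-r$.
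By \eqref{cons}, the auxiliary amplitudes are always at most $r$, and at $\tau=0$ all amplitudes outside generation $J$ tend to zero with $r$.
The sum $\sum|\xi|^2a_\xi^2$ is conserved by \eqref{3W}.
For small $r$, \eqref{sizes} therefore gives
\[ |a(0)|_s^2\lec2^{-J(s-1)},\qquad |a^\infty|_s\sim1,\qquad \sup_\tau|a(\tau)|_s\lec1. \]
We finish the proof by dilating $\Lambda$ into $\Z^2$ and using the scaling $a\mapsto ca(c\tau)$.

\section{Resonant solutions in one dimension}\label{sec:1d}

We write $\|\cdot\|$ for the $L^2$ norm.
Multiplying by $e^{2it\|u\|^2}$, we replace \eqref{NLS} from now on by
\begin{equation}\label{W}
i\p_tu+\Delta u=(|u|^2-2\|u\|^2)u.
\end{equation}
Its flow on $L^2(\T)$ is real analytic \cite{B93}.

We identify a sequence $(z_n)$ with $\sum z_ne^{inx}$ and recall the Birkhoff map \cite{GK,KST}.
After a linear normalization, it is a real analytic symplectic diffeomorphism $\Phi:u\mapsto z$ of $L^2(\T)$ with the following properties.
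\begin{itemize}
\item $\Phi(0)=0$, $d\Phi(0)=\mathrm{Id}$, and $\Phi$ is a real analytic diffeomorphism of each $H^k$, $k\in\N$.
\item $\Phi^{\pm1}-\mathrm{Id}$ are real analytic from $H^1$ to $H^2$.
\item The mass and the momentum are $\sum|z_n|^2$ and $\sum n|z_n|^2$. Thus $\Phi$ commutes with phase rotations and translations.
\item On $H^1$ the flow of \eqref{W} is $z_n\mapsto e^{-it\Omega_n(z)}z_n$, where $\Omega_n$ is real analytic and depends only on $|z|=(|z_k|)_k$.
\end{itemize}
By symplectic duality and interpolation,
\begin{equation}\label{smooth}
\|(d\Phi^{\pm1}-\mathrm{Id})f\|_{H^{\sigma+1}}\lec\|f\|_{H^\sigma},\qquad -2\le\sigma\le1,
\end{equation}
locally uniformly in the base point in $H^1$.
By Galilean invariance, $u\mapsto e^{-ilx}\Phi(e^{ilx}u)$ has the same properties for each $l\in\Z$, with frequencies $\Omega_{n+l}-2nl-l^2$.

Let $S\subset\Z$ be finite, and let $\rho=(\rho_n)_{n\in S}$ be positive.
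The \emph{finite-gap torus} $\cT$ with radii $\rho$ consists of the smooth functions
\begin{equation}\label{harm}
U_\theta=\Phi^{-1}\big((\rho_ne^{-i\theta_n})_{n\in S}\big)=\sum_\nu c_\nu e^{i(\ell(\nu)x-\nu\cdot\theta)},\qquad\theta\in\T^S.
\end{equation}
Here $\nu$ runs over the elements of $\Z^S$ with $\sum\nu_n=1$, and $\ell(\nu)=\sum n\nu_n$.
The flow on $\cT$ is $\dot\theta=\Omega:=(\Omega_n(\rho))_{n\in S}$.

We call $\cT$ \emph{simply resonant} if exactly one of these $\nu$, say $\nu_*$, has $\nu\cdot\Omega\in\Z$, and if moreover
\[ \nu_*\cdot\Omega=\ell(\nu_*)^2,\qquad c_{\nu_*}\ne0. \]

\begin{prop}\label{prop:dense}
The union of the simply resonant tori is dense in $H^2(\T)$.
\end{prop}

We begin with two lemmas valid for any finite-gap torus.

\begin{lem}\label{lem:freq}
The functions $\Omega_n-n^2$, restricted to real sequences, extend holomorphically to a common complex $\ell^2$-neighborhood of $\{\mu\rho\mid0\le\mu\le1\}$, where they are uniformly bounded.
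\end{lem}

\begin{proof}
The time-one map in Birkhoff coordinates, restricted to real sequences, has a bounded holomorphic extension to a convex neighborhood of this segment.
Its $n$-th component vanishes on $\{z_n=0\}$, so it equals $z_nG_n(z)$.
By the maximum principle in $z_n$, the $G_n$ are uniformly bounded on a smaller neighborhood.
At real points $|G_n|=1$, so Cauchy's estimate gives $|G_n|\ge1/2$ on a still smaller one.
There $\Omega_n=i\log G_n$ has uniformly bounded derivatives, and $\Omega_n(0)=n^2$.
\end{proof}

Let $\theta(t)$ be a $C^1$ curve with bounded derivative, and regard $U=U_{\theta(t)}$ as a function of $x_1$.
We set
\[ V:=2(|U|^2-\|U\|^2),\qquad Lv:=i\p_tv+\Delta v-Vv-U^2\bar v,\qquad e_k:=e^{i(k\cdot x-|k|^2t)}. \]

\begin{lem}\label{lem:quasi}
Let $k\in\Z^2$ with $|k_1|\sim|k|\sim N\gg1$.
There are functions $\psi_{k,\alpha}$, real linear in $\alpha\in\mathbb C$, such that for $|\alpha|\le1$
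\[ \psi_{k,\alpha}=\alpha e_k+O(N^{-1}),\qquad L\psi_{k,\alpha}=O(N^{-2}+N^{-1}|\dot\theta-\Omega|). \]
The errors have the form $f_1e_k+f_2\bar e_k$, where $f_1,f_2$ are functions of $(t,x_1)$ obeying these bounds with all their $x_1$-derivatives.
Moreover, $\Omega_n(\rho)=n^2+O(n^{-2})$.
\end{lem}

\begin{proof}
Write $\p=\p_{x_1}$.
Define mean zero functions $A_1,A_2$ by
\[ 2i\p A_1=V,\qquad 2i\p A_2=VA_1-i\Omega\cdot\p_\theta A_1-\p^2A_1. \]
Both right sides have mean zero.
Put
\[ A=1+\frac{A_1}{k_1}+\frac{A_2}{k_1^2},\qquad B_0=-\frac{U^2\bar A}{2|k|^2},\qquad B=B_0-\frac{ik_1}{|k|^2}\p B_0, \]
and $\psi_{k,\alpha}=\alpha Ae_k+\bar\alpha B\bar e_k$.
The coefficients of $\alpha e_k$ and $\bar\alpha\bar e_k$ in $L\psi_{k,\alpha}$ are
\[ (i\p_t+\p^2+2ik_1\p-V)A-U^2\bar B,\qquad (i\p_t+\p^2-2ik_1\p-2|k|^2-V)B-U^2\bar A, \]
and they have the required size.

Now take $k=(n,0)$ and $\theta=\Omega t$.
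Then $\psi_{k,1}$ solves the linearization of \eqref{W} at $U$ up to $O(n^{-2})$.
Hence $\eta:=e^{in^2t}(d\Phi(U)\psi_{k,1})_n$ satisfies $i\dot\eta=(\Omega_n(\rho)-n^2)\eta+O(n^{-2})$.
By \eqref{smooth}, $\eta=1+O(|n|^{-1})$ for all $t$.
Averaging over a long time interval gives the last claim.
\end{proof}

The function $\Omega_n$ is even in each variable.
Thus, for $|z|$ and $|z'|$ near $\rho$ in $\ell^2$, Lemma~\ref{lem:freq} gives, uniformly in $n$,
\begin{equation}\label{freq}
\begin{split}
|\Omega_n(z)-\Omega_n(z')|&\lec\big\||z|-|z'|\big\|,\\
|\Omega_n(z)-\Omega_n(\rho)|&\lec\sum_{k\in S}\big||z_k|-\rho_k\big|+\sum_{k\notin S}|z_k|^2.
\end{split}
\end{equation}

To prove Proposition~\ref{prop:dense} we add three modes $M-1,M,M+1$ to $S$, with $M$ large.
For integers $n_\pm\ge1$ put $r=n_++n_-$ and $l=n_+-n_-$.
Let $\nu$ have the entries $\nu_{M\pm1}=n_\pm$, $\nu_M=1-r$, and no others.
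Then $\ell(\nu)=M+l$.

Taylor expansion of $\Phi^{-1}$ in $z_n,\bar z_n$ shows that, as a function of the radii $z_n$,
\[ c_\nu=z_{M+1}^{n_+}z_{M-1}^{n_-}z_M^{r-1}\gamma_\nu. \]
Here $\gamma_\nu$, like $\Omega_n$, is an analytic function of the actions $z_n^2$.
We evaluate these functions at $z=\mu\rho+\sqrt m\,e^{iMx}$.
By Lemma~\ref{lem:freq} and the analyticity of $\Phi^{-1}$ on $L^2$, they are holomorphic in $(\mu,m)\in D\times\{|m|<m_0\}$.
The complex domain $D\supset[0,1]$ and the number $m_0$ do not depend on $M$ or $\nu$.

\begin{lem}\label{lem:plane}
At $\mu=0$ we have
\begin{equation}\label{bog}
\Omega_{M+j}=M^2+2Mj-m+\sqrt{j^4+2mj^2}.
\end{equation}
There is $m_1>0$, independent of $M$ and $\nu$, such that $\gamma_\nu(0,m)\ne0$ whenever $m$ is real, $0<|m|\le m_1$ and $r\sqrt{1+2m}-m=l^2$.
\end{lem}

\begin{proof}
By Galilean invariance we may compute with $M=0$, and by analyticity we may derive the formulas for $m>0$.
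The symmetries give $\Phi^{-1}(\sqrt m)=\kappa_0\sqrt m$ with $|\kappa_0|=1$.
This solution rotates like $e^{imt}$, so $\Omega_0=-m$.
In the rotating frame, the linearized equation on the span of $e^{\pm ijx}$ has the eigenvalues $\pm i\sqrt{j^4+2mj^2}$.
Since $d\Phi$ preserves this span and $\Omega_j=j^2$ at $m=0$, we obtain \eqref{bog}.

Put $\omega=\sqrt{1+2m}$.
Expand $e^{-imt}u/(\kappa_0\sqrt m)$ and its conjugate in $z_{\pm1},\bar z_{\pm1}$, and keep the terms free of $\bar z_{\pm1}$.
We obtain power series $q,\tilde q$ in $z_{\pm1}e^{\pm ix-i\omega t}$, with constant term $1$, which solve
\begin{equation}\label{qq}
iq_t+q_{xx}=m(q\tilde q-1)q,\qquad -i\tilde q_t+\tilde q_{xx}=m(q\tilde q-1)\tilde q.
\end{equation}
The coefficients of degree $(n_+,n_-)$ satisfy a linear system with determinant $l^4+2ml^2-r^2\omega^2$.
Outside a countable set of $m$, this is nonzero in every total degree at least $2$.
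The linear terms then determine $q$ and $\tilde q$.

An explicit solution is the two-soliton formula in Hirota's form \cite{Hi}:
\begin{gather*}
q=\frac{F(\zeta E)}{F(E)},\qquad \tilde q=\frac{F(E/\zeta)}{F(E)},\qquad \zeta=\frac{\omega+1}{\omega-1},\\
F(E)=(1+E_+)(1+E_-)-\omega^{-2}E_+E_-,
\end{gather*}
where $E_\pm$ are constant multiples of $e^{\pm ix-i\omega t}$.\footnote{With $G=F(\zeta E)$ and $\tilde G=F(E/\zeta)$, one checks $i(G_tF-GF_t)+G_{xx}F-2G_xF_x+GF_{xx}=0$ and $2(FF_{xx}-F_x^2)=m(F^2-G\tilde G)$ by comparing coefficients. These identities imply \eqref{qq}.}
Let $\kappa_\pm$ be the coefficient of $z_{\pm1}e^{\pm ix}$ in $u$.
Matching the linear terms gives $E_\pm=\kappa_\pm\sqrt m\,z_{\pm1}e^{\pm ix-i\omega t}/(\kappa_0(1+\omega))$.

Now $q=\zeta+(1-\zeta)\big(1-(1+\omega^{-1})^2E_+E_-\big)/F$, and the coefficient of $E_+^{n_+}E_-^{n_-}$ in $1/F$ is $(-1)^r\sum_k\binom{n_+}k\binom{n_-}k\omega^{-2k}$.
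It follows that
\begin{gather*}
\gamma_\nu(0,m)=(-1)^{r+1}\kappa_+^{n_+}\kappa_-^{n_-}\big(\kappa_0(1+\omega)\big)^{1-r}H(\omega),\\
H(\omega):=\sum_{k\ge1}\binom{n_+-1}{k-1}\binom{n_--1}{k-1}\omega^{-2k}\Big(\frac rk-2-2\omega\Big).
\end{gather*}
The functions $\kappa_0,\kappa_\pm$ are holomorphic in $m$, bounded uniformly in $M$, and equal to $1$ at $m=0$.
So they do not vanish for $|m|\le m_1$.

Under the hypothesis, $\omega^2-2r\omega+2l^2-1=0$ and $0<|\omega-1|<1/2$.
Thus $\omega$ is a quadratic irrational, with conjugate $2r-\omega>r$.
Every nonzero term of $H(2r-\omega)$ is negative.
Since $H$ has rational coefficients, $H(\omega)\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
It suffices to approximate a given $\rho$ by the radii of simply resonant tori.
Put
\[ \omega_M(\mu,m):=\tfrac12(\Omega_{M+1}+\Omega_{M-1})-\Omega_M. \]
These functions are uniformly bounded.
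We have $\omega_M(0,m)=\sqrt{1+2m}$, and $\omega_M(\mu,0)\to1$ for $0<\mu\le1$ by Lemma~\ref{lem:quasi}.
By Montel's theorem, a subsequence converges to a function $\omega_\infty$ with $\omega_\infty(\cdot,0)\equiv1$ and $\p_m\omega_\infty(0,0)=1$.

The zeros of $\p_m\omega_\infty(\cdot,0)$ are isolated.
Choose a domain $D'\Subset D$ whose closure avoids them, and which contains $0$ and a real $\mu_0$ as close to $1$ as we wish.
By Rouch\'e's theorem there is $m_2\le m_1$ with the following property.
Any holomorphic function uniformly close to $\omega_\infty-1$ has, for each $\mu\in D'$, exactly one zero $m(\mu)$ in $|m|<m_2$.
This zero is simple and holomorphic in $\mu$.
We now fix a large $M$ in the subsequence.

Let $S'=S\cup\{M,M\pm1\}$.
By \eqref{bog}, which holds with any center, the Jacobian matrix of the map
\begin{equation}\label{twist}
(z_n^2)_{n\in S'}\mapsto(\Omega_n)_{n\in S'}
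\end{equation}
is $-\mathrm{Id}$ at the origin.
So it is invertible at some real point $(\mu_*,m_*)$, with $m_*>0$, arbitrarily close to $(\mu_0,0)$.

Let $l\to\infty$, and take $r\equiv l\pmod2$ with $r\ne l^2$ and $l^2/r\to\omega_M(\mu_*,m_*)$.
Then
\[ r^{-1}\big(\nu\cdot\Omega-(M+l)^2\big)\to\omega_M-\omega_M(\mu_*,m_*) \]
uniformly.
For large $l$, the left side thus has a curve of simple zeros $m(\mu)$, $\mu\in D'$.
It is real for real $\mu$, and $m(\mu_*)$ is close to $m_*$.
By \eqref{bog}, $m(0)$ solves $r\sqrt{1+2m}-m=l^2$, so $m(0)\ne0$.
Lemma~\ref{lem:plane} shows that $\gamma_\nu(\mu,m(\mu))$ is not identically zero.
It is therefore nonzero at some real $\mu$ close to $\mu_*$.

Near this point, the hypersurface $\nu\cdot\Omega=\ell(\nu)^2$ is a graph over the actions other than $z_M^2$.
Hence it has an open part on which all actions are positive, $c_\nu\ne0$, and \eqref{twist} is a local diffeomorphism.
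No other $\nu'$ with $\sum\nu'_n=1$ is parallel to $\nu$.
So almost every point of this part is simply resonant.
\end{proof}

\section{The linearized equation}\label{sec:lin}

In this section and the next, we fix a simply resonant torus $\cT$, and $\Lambda,a$ as in Theorem~\ref{thm:3W}.
After a Galilean transformation we have $\ell(\nu_*)=\nu_*\cdot\Omega=0$.
Put $c(\theta):=c_{\nu_*}e^{-i\nu_*\cdot\theta}$.

Let $N\to\infty$ through integers, and choose $\e$ with $1/\e\in2\pi\Z$ such that $\e N^s$ has a positive limit.
Thus $N^{-2}\ll\e\ll N^{-1}$.
The symbol $o(\cdot)$ refers to this limit.

All functions will be $2\pi/N$-periodic in $x_2$.
Let $P_0$ be the average in $x_2$, let $P_\perp=1-P_0$, and call $v$ \emph{transverse} if $P_0v=0$.
We write
\[ \|v\|_X:=\|(1-N^{-2}\Delta)v\|,\qquad v_k(t):=\int v\bar e_k\,dx. \]
We work on time intervals $I$ of length $O(1/\e)$, with a curve $\theta$ such that $|\dot\theta-\Omega|\lec\e$.

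\begin{lem}\label{lem:L}
Let $v$ be transverse, $Lv=f$ on $I$, and $t,t'\in I$.
For $Y=L^2$ or $X$ and large $N$,
\begin{equation}\label{Lbound}
\|v\|_{L^\infty Y}\le C\big(\|v(t')\|_Y+\|f\|_{L^1Y}\big),
\end{equation}
with $C$ independent of $\e|I|$.
If $\|v\|\lec1$ and $\|f\|\lec\e$ on $I$, then
\begin{align}
\|v(t)\|^2-\|v(t')\|^2&=2\operatorname{Im}\int_{t'}^t\!\int f\bar v+o(1),\label{mass}\\
v_k(t)-v_k(t')&=-i\int_{t'}^tf_k+o(1)\qquad\text{for }|k_1|\sim|k|\sim N.\label{mode}
\end{align}
\end{lem}

\begin{proof}
Put
\[ \mathcal B(v):=\sum_{k,k'}\frac{\widehat{U^2}(k+k')}{|k|^2+|k'|^2}\overline{\hat v(k)\hat v(k')}. \]
Since $|k|,|k'|\ge N$, we have $|\mathcal B(v)|\lec N^{-2}\|v\|^2$ and
\[ \frac d{dt}\big(\|v\|^2+2\operatorname{Re}\mathcal B(v)\big)=2\operatorname{Im}\int f\bar v+O\big(N^{-2}\|v\|(\|v\|+\|f\|)\big). \]
As $N^{-2}|I|=o(1)$, this proves \eqref{mass}, and \eqref{Lbound} in $L^2$.

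If $f=0$, then $\|L\p_tv\|\lec\|v\|$ and $\|v\|_X\sim\|v\|+N^{-2}\|\p_tv\|$.
This and Duhamel's formula give \eqref{Lbound} in $X$.

For \eqref{mode}, we use
\[ \frac d{dt}\operatorname{Im}\int v\bar\psi=\operatorname{Re}\int(v\overline{L\psi}-f\bar\psi) \]
with $\psi=\psi_{k,1}$ and $\psi=\psi_{k,i}$.
\end{proof}

We next add high frequencies on the axis to the background.
For $\tau_0\in\N$ put $t_j=j\tau_0/\e\in2\pi\Z$ and $I_j=[t_{j-1},t_j]$.
On $I_j$ consider
\begin{equation}\label{model}
Lv=Q'(G)v:=2(\bar UG+U\bar G)v+2UG\bar v,\qquad G=\e\sum_{K\in Z}G_Ke_{(NK,0)},
\end{equation}
where the constants $G_K$ satisfy $2|c_{\nu_*}G_K|=|a^\infty_{(K,0)}|$.
Let $A:v(t_j)\mapsto v(t_{j-1})$ be its backward propagator on transverse functions.

Define the finite set
\[ \cC:=\{\xi\in\Z^2\mid\xi_2\ne0,\ |\xi|^2=K\xi_1\text{ for some }K\in Z\}. \]
For $\xi\in\cC$ the number $K=K(\xi)$ is unique, and $\xi^*:=(K,0)-\xi\in\cC$.
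We have $\xi_1\ne0$, and $\xi_1\notin Z$ by Theorem~\ref{thm:3W}(ii).

Let $\varsigma_K$ be the phase of $-ic(\theta(t_j))G_K$, that is, this number divided by its modulus.
Put
\begin{equation}\label{defy}
y(v):=\Big(\hat v(N\xi)-\varsigma_{K(\xi)}\overline{\hat v(N\xi^*)}\Big)_{\xi\in\cC,\ \xi_2>0}.
\end{equation}
Let $\Pi$ be the real orthogonal projection with $\ker\Pi=\ker y$.
Let $\Gamma$ be the diagonal matrix with entries $\exp(\tau_0|a^\infty_{(K(\xi),0)}|)$.

\begin{lem}\label{lem:dich}
There are $C_0$, independent of $\tau_0$, and $C_1=C_1(\tau_0)$ with the following property.
Given $\delta>0$, if $N$ is large and $\e^{-1}\sup|\dot\theta-\Omega|$ is small, then for $Y=L^2$ or $X$
\begin{gather*}
|y(Av)-\Gamma y(v)|\le\delta\|v\|,\\
\|A(1-\Pi)v\|_Y\le C_0\tau_0^2\|v\|_Y,\qquad \|A\Pi v\|_Y\le C_1|y(v)|.
\end{gather*}
\end{lem}

\begin{proof}
First let $v$ be any transverse function with $\|v\|\lec1$ and $\|Lv\|\lec\e$.
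We expand $U$ by \eqref{harm}.
The series converges absolutely, so we may treat each $\nu$ separately.
We use two facts about oscillatory terms.

(a) We have $\|(\dot v_k)_k\|_{\ell^2}\lec1$.
So a factor $e^{iDt}$ with $|D|\ge R$ yields a gain $O(1/R)$ after integration by parts.

(b) Let $\phi$ be a product of finitely many $v_k$ or $\bar v_k$ with $|k_1|\sim|k|\sim N$, and fix $D\in\Z$ with $(\nu,D)\ne(\nu_*,0)$.
Then $\e\int\phi\,e^{i(Dt\pm\nu\cdot\theta)}dt=o(1)$ over any subinterval of $I_j$.
Indeed, $D\pm\nu\cdot\Omega\ne0$, and by \eqref{mode} a shift by half a period changes the sign of the integrand up to $o(1)$.

Apply \eqref{mode} with $k=N\xi$, $\xi\in\cC$, and $f=Q'(G)v$.
The terms of $\bar UGv$, $U\bar Gv$ and $UG\bar v$ carry factors $e^{iDt}$, with $D$ equal to
\begin{gather*}
2N^2K(\xi_1-K)+O(N),\qquad -2N^2K\xi_1+O(N),\\
2N^2(|\xi|^2-K\xi_1)+2N(K-\xi_1)\ell(\nu)+\ell(\nu)^2,
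\end{gather*}
respectively.
Only the third, with $K=K(\xi)$ and $\ell(\nu)=0$, stays bounded.
By (a) and (b), solutions of \eqref{model} satisfy
\begin{equation}\label{channel}
v_{N\xi}(t)-v_{N\xi}(t_j)=-2i\e\int_{t_j}^tc(\theta)G_{K(\xi)}\overline{v_{N\xi^*}}+o(1).
\end{equation}
Since $c(\theta)$ is nearly constant on $I_j$, this gives the first estimate.
It also shows that if $y(v(t_j))=0$, then $|v_{N\xi}|\le C\|v(t_j)\|$ on $I_j$, with $C$ independent of $\tau_0$.

Next, we claim that for any $v$ as above and any interval $I\subset I_j$,
\begin{equation}\label{pair}
\Big|\int_I\!\int UG\bar v^2\Big|\le C\e\int_I\sum_{\xi\in\cC}|v_{N\xi}|^2+o(1).
\end{equation}
For fixed $\nu$ and $K$, the integrand is a multiple of $\e e^{-i\nu\cdot\theta}\sum e^{iDt}\bar v_k\bar v_{k'}$, where
\[ k+k'=(NK+\ell(\nu),0),\qquad D=|k|^2+|k'|^2-N^2K^2. \]
The part $|D|\ge R$ contributes $O(1/R)$, by (a) and the Cauchy-Schwarz inequality.
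There are $O(R)$ pairs with $|D|<R$.
They satisfy $|k|,|k'|\lec N$ and $k_1k_1'=k_2^2+O(N)$, so $|k_1|\sim|k_1'|\sim N$.
By (b), only $\nu=\nu_*$ and $D=0$ survive.
In that case $k_1/N$ is a rational root of $x^2-Kx+(k_2/N)^2$, hence an integer, and $k\in N\cC$.
This proves \eqref{pair}.

Now let $v$ solve \eqref{model} with $y(v(t_j))=0$.
The potential $\bar UG+U\bar G$ is real, so \eqref{mass} and \eqref{pair} give $\|v\|\le C\tau_0^{1/2}\|v(t_j)\|$ on $I_j$.
The function $\tilde v=N^{-2}\p_tv$ solves \eqref{model} up to an error $O(\e\|v\|)$, and $|\tilde v_{N\xi}|\le C\|v\|$.
Applying \eqref{mass} and \eqref{pair} to $\tilde v$, we get $\|v\|_X\le C\tau_0^{3/2}\|v(t_j)\|_X$.
This gives the second estimate.
The third follows from \eqref{Lbound} and Gronwall's inequality.
\end{proof}

Take $0<\chi\le\min_K|a^\infty_{(K,0)}|$ with $|a(\tau)-a^\infty|\lec e^{-\chi\tau}$, and put $\lambda:=e^{\chi\tau_0/3}$.
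Then $\Gamma\ge\lambda^3$.
We fix $\tau_0$ so large that $C\tau_0^2\le\lambda/8$ for each constant $C$ below that is independent of $\tau_0$.

\section{Construction of one cascade}\label{sec:one}

Fix $\theta^0\in\T^S$ and put $b:=ia/(2\overline{c(\theta^0)})$.
Then \eqref{3W} becomes
\begin{equation}\label{beq}
i\frac{db_\xi}{d\tau}=2\overline{c(\theta^0)}\sum b_{\xi'}b_{\xi''}+2c(\theta^0)\sum\bar b_{\xi'}b_{\xi+\xi'},
\end{equation}
with the same ranges of summation.
Set
\[ h_*:=\e\sum_{\xi\in\Lambda}b_\xi(\e t)e_{N\xi},\qquad g_*:=P_0h_*,\qquad v_*:=P_\perp h_*. \]
Let $U'$ be the one dimensional solution whose coordinates $z'=\Phi(U')$ satisfy
\[ z'(0)=\Phi(U_{\theta^0})+\e\sum_{K\in Z}b^\infty_{(K,0)}e^{iNKx}, \]
and let $\cT'$ be its torus.

\begin{prop}\label{prop:one}
For large $N$ there is an $H^2$ solution $u$ of \eqref{W} such that $\|u(t_j)-U'(t_j)\|_X=O(\lambda^{-2j})$ as $j\to\infty$.
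It has the form $u=U_{\theta(t)}+h$, where $\theta(0)=\theta^0+o(1)$ and
\[ \|h(0)-h_*(0)\|_X=o(\e),\qquad \sup_{t\ge0}\|h\|_X\lec\e, \]
\[ \sup_{t\ge0}\|h\|_{H^s}\le\e N^s\big(\sup_\tau|b(\tau)|_s+o(1)\big). \]
\end{prop}

For a solution near $\cT$ we write
\[ z=\Phi(P_0u),\quad \theta_n=-\arg z_n\ (n\in S),\quad g=P_0u-U_\theta,\quad v=P_\perp u, \]
and we consider the regime
\begin{equation}\label{regime}
\|g\|_X+\|v\|_X\lec\e.
\end{equation}
There $g=o(1)$ in $H^1$.
By \eqref{smooth}, the operators $d\Phi^{\pm1}$ are bounded on $X$, and they equal $\mathrm{Id}+o(1)$ on functions with frequencies of size $N$.

Put $Q(h):=\bar Uh^2+2U(|h|^2-\|h\|^2)$.
Then \eqref{W} reads
\begin{equation}\label{system}
\begin{split}
Lv&=Q'(g)v-4\operatorname{Re}\langle g,U\rangle v+P_\perp Q(v)+\text{cubic terms},\\
i\dot z-\Omega(z)z&=f:=-i\,d\Phi(P_0u)\big[iP_0Q(v)+\text{cubic terms}\big].
\end{split}
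\end{equation}
The cubic terms are cubic in $(g,v)$.
They contain at least one factor $v$ in the first line, and at least two in the second.

On the lattice $\Z\times N\Z$ we have $\|f_1f_2\|_X\lec N^{1/2}\|f_1\|_X\|f_2\|_X$.
Since $N\e=o(1)$, the cubic terms are $o(\e)\|v\|_X$ and $o(1)\|v\|_X^2$, respectively, and $\|f\|_X=o(\e)$.
By \eqref{freq}, $|\dot\theta-\Omega|\lec\e$.

For the quadratic terms we need to avoid the loss $N^{1/2}$.
On a unit time interval put
\[ [f]_Y^2:=\|f\|_{L^\infty Y}\big(\|f\|_{L^\infty Y}+\|(i\p_t+\Delta)f\|_{L^\infty Y}\big). \]
Then, for $Y=L^2$ or $X$,
\begin{equation}\label{bil}
\|f_1f_2\|_{L^2Y}+\|\bar f_1f_2\|_{L^2Y}\lec[f_1]_X[f_2]_Y.
\end{equation}
Indeed, split each function into pieces with frequencies in $[Nn_1,N(n_1+1))\times\{Nn_2\}$, $n\in\Z^2$.
By Bourgain's one dimensional embedding $X^{0,3/8}\subset L^4$ \cite{B93} and interpolation, each piece satisfies $\|\cdot\|_{L^4}\lec[\,\cdot\,]_{L^2}$.
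We then sum, using $\langle n\rangle^{-2}\in\ell^2(\Z^2)$.

In the regime \eqref{regime} we have
\begin{equation}\label{modul}
\|(i\p_t+\Delta)g\|_X\lec\e,\qquad \|(i\p_t+\Delta)v\|_X\lec\|v\|_X.
\end{equation}
Hence, on unit intervals,
\begin{equation}\label{crude}
\|Lv\|_{L^1X}\lec\e\|v\|_{L^\infty X},\qquad \|f\|_{L^1X}\lec\|v\|_{L^\infty X}^2.
\end{equation}

We measure the distance from $h_*$ by $\cE=\cE_0+\cE_1+\cE_2$, where
\begin{gather*}
\cE_0=\e^{-1}\|v-v_*\|_X,\qquad \cE_1=\e^{-1}\sum_{n\in S}\big||z_n|-\rho_n\big|,\\
\cE_2=|\theta-\theta^0-\Omega t|+\e^{-1}\|(z_n)_{n\notin S}-g_*\|_X.
\end{gather*}

\begin{lem}\label{lem:error}
Assume \eqref{regime} on an interval in $[0,O(1/\e)]$, and let $\|v\|_X+\|v_*\|_X\le\alpha\e$ there, with $\alpha\lec1$.
Then there is a transverse $\tilde v=v_*+o(\e)$ in $X$ such that on each unit subinterval
\[ \|(L-Q'(g_*))(v-\tilde v)\|_{L^1X}\lec\e^2\big(\alpha^{1/2}\sup\cE+o(1)\big). \]
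Let $\bar\cE$ be the supremum of $\cE$ over the adjacent unit intervals.
Between any two times, $\cE_1$ and $\cE_2$ change by at most
\[ C\e\int\alpha\bar\cE\,dt+o(1)\qquad\text{and}\qquad C\e\int(\cE_1+\alpha\bar\cE)\,dt+o(1), \]
respectively, with $C$ independent of $\tau_0$.
\end{lem}

\begin{proof}
We first construct $\tilde g+\tilde v=h_*+o(\e)$, with $\tilde g$ one dimensional and without modes in $S$, such that in $X$
\begin{equation}\label{app}
\begin{split}
L\tilde v&=Q'(g_*)v_*+P_\perp Q(v_*)+O(\e^2\alpha\cE_2)+o(\e^2),\\
(i\p_t-\Omega(z))\tilde g&=P_0Q(v_*)+O(\e^2(\cE_1+\alpha\cE_2))+o(\e^2).
\end{split}
\end{equation}
Expand $Q'(g_*)v_*+Q(v_*)$ by \eqref{harm}.
Each term has the form
\[ \e^2\phi(\e t)e^{i(Dt\pm\nu\cdot\theta)}e_k,\qquad k=N(\xi\pm\xi')\mp(\ell(\nu),0),\quad\xi,\xi'\in\Lambda, \]
where the sign in $\xi\pm\xi'$ is independent of the other two.
We have $\xi\pm\xi'\ne0$, by (ii) and the subtraction of $\|h\|^2$ in $Q$.

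If $|\xi\pm\xi'|^2\ne|\xi|^2\pm|\xi'|^2$, then $|D|\gtrsim N^2$.
Otherwise $\xi\pm\xi'\in\Lambda$ by (i), and its first coordinate is nonzero.
Then $|D|\gtrsim N$ unless $\ell(\nu)=0$, in which case $D=0$.
No triad has two members on the axis.
So by \eqref{beq}, the terms with $D=0$ and $\nu=\nu_*$ add up to $(i\p_t+\Delta)h_*+O(\e^2\alpha\cE_2)$.

We divide each of the other terms by $-(D\pm\nu\cdot\Omega)\ne0$ and add it to $h_*$.
In the transverse terms with $D=0$, including those of $v_*$, we replace each multiple $\beta e_k$ by $\psi_{k,\beta}$.
Lemma~\ref{lem:quasi} and \eqref{freq} then give \eqref{app}, if we truncate the sum over $\nu$ at an order tending to infinity slowly enough.

Now subtract \eqref{app} from \eqref{system}, and put $r=v-v_*$, $r^0=g-g_*$.
By \eqref{smooth}, $\|r^0\|_X\lec\e(\cE+o(1))$.
Apart from $Q'(g_*)r$, the remaining terms are as follows.
The products of $v_*$ with $r$ or $r^0$, and the term $\operatorname{Re}\langle g,U\rangle v$, are $O(\e^2(\alpha\cE+o(1)))$.
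The products of $r$ with $r^0$ and with $r$ are bounded in $L^1X$, by \eqref{bil} and \eqref{modul}, by multiples of $\e^2(\alpha^{1/2}\sup\cE+o(1))$ and $\e^2\alpha\sup\cE$, respectively.
This proves the first claim.

In the same way, $f=P_0Q(v_*)+O(\e^2(\alpha\sup\cE+o(1)))$ in $L^1X$.
The components of $P_0Q(v_*)$ in $S$ are $o(\e^2)$.
Since the $\Omega_n$ are real, the other claims follow from \eqref{freq} and \eqref{app}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
At a time $t_j$ we define $y$ and $\Pi$ by \eqref{defy}, with $\varsigma_K$ the phase of $-ic(\theta)z_{NK}$.
Put $y_j=y(v(t_j))$ and $d(t)=\big\||z(t)|-|z'|\big\|_X$.
Enlarge $C_1$ so that $\|\Pi v\|_X\le C_1|y(v)|$.
We choose $\delta$ small, then $\eta$ small, then $N$ large.

\emph{One step backward.}
Suppose that $d(t_j)\le\eta\e$ and $\|v(t_j)\|_X\le\eta\e$.
By \eqref{Lbound}, \eqref{crude} and continuity, \eqref{regime} holds on $I_j$, and there
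\begin{equation}\label{dstep}
\|v\|_X\lec\|v(t_j)\|_X,\qquad |d-d(t_j)|\lec\e^{-1}\|v(t_j)\|_X^2.
\end{equation}
By \eqref{freq} and Lemma~\ref{lem:quasi}, both $\dot\theta-\Omega$ and $\Omega_{NK}(z)-N^2K^2$ are $O(\eta\e)$.
Hence $\|g-G\|_X\lec\eta\e$, where $G$ is as in \eqref{model} and $G_K$ has the phase of $z_{NK}(t_j)$.
The $\varsigma_K$ at the two ends of $I_j$ differ by $O(\eta)$.

By \eqref{bil}, $v$ solves \eqref{model} up to an error $O(\eta^{1/2}\|v(t_j)\|_X)$ in $L^1(I_j;X)$.
Lemma~\ref{lem:dich} gives
\begin{equation}\label{step}
\begin{split}
|y_{j-1}-\Gamma y_j|&\le2\delta\|v(t_j)\|_X,\\
\|v(t_{j-1})\|_X&\le\tfrac\lambda4\|v(t_j)\|_X+C_1|y_j|.
\end{split}
\end{equation}
Thus the cone $\|v\|_X\le C_1|y|$ is backward invariant.
In it $|y_{j-1}|\ge\lambda^2|y_j|$, and $\operatorname{Re}\langle y_{j-1},y_j\rangle>0$ unless $y_j=0$.

\emph{Existence for large times.}
Put $R=\eta\e/C_1$.
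Fix $j_0$, independent of $N$, such that $\|v_*\|_X\le R/2$ for $t\ge t_{j_0}$.
For $J>j_0$ we solve backward from $u(t_J)=U'(t_J)+v$, where $v\in\operatorname{ran}\Pi$ is parametrized by $y_J$.

Let $D_j$ be the open set of those $y_J$ for which $|y_i|<R$ for all $j\le i\le J$.
By downward induction, on $\overline{D_j}$ the solution stays in the cone and $|y_i|\le R\lambda^{-2(i-j)}$.
Then $d(t_j)\lec\eta^2\e$ by \eqref{dstep}, so the next step is allowed.

Each $y_j$ vanishes only at $y_J=0$, and consecutive ones have a positive inner product.
So $y_{j_0}$ has degree one on $D_{j_0}$.
On the boundary, $|y_{j_0}|=R>|y(v_*(t_{j_0}))|$.
Therefore some $y_J\in D_{j_0}$ gives
\begin{equation}\label{bc}
y\big((v-v_*)(t_{j_0})\big)=0.
\end{equation}
Let $\theta'$ denote the angles of $z'$ in $S$.
Integrating the second line of \eqref{system} from $t_J$ and using \eqref{freq}, we obtain on $I_j$, $j_0<j\le J$,
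\begin{equation}\label{decay}
\e^{-1}\big(\|v\|_X+d+\|(z_n-z'_n)_{n\notin S}\|_X\big)+|\theta-\theta'|\lec\eta\lambda^{-2(j-j_0)}.
\end{equation}
Let $J\to\infty$ with $N$ fixed.
A subsequence of $u(t_{j_0})$ converges weakly in $H^2$ and strongly in $H^s$.
The limit solution satisfies \eqref{bc}, and \eqref{decay} for all $j>j_0$.
This proves the convergence to $U'$.

\emph{Identification of the profile.}
We have $\theta'=\theta^0+\Omega t+O(\e^2t)$ and $\Omega_{NK}(z')=N^2K^2+o(\e)$.
Pass to any subsequence of $N$ along which the limits
\[ q_j=\lim\cE(t_j),\qquad p_j=\lim\e^{-1}\big|y((v-v_*)(t_j))\big| \]
exist for all $j\ge j_0$.
Then $p_{j_0}=0$, and $q_j\lec\lambda^{-2j}$ by \eqref{decay}.

On each fixed $I_j$ we apply Lemma~\ref{lem:error} with $\alpha\lec\eta$, noting that the coefficients of $g_*-G$ are $O(\eta\e)$.
Gronwall's inequality gives $\sup_{I_j}\cE\lec\cE(t_j)+o(1)$.
We insert this bound in the same lemma and use Lemma~\ref{lem:dich}, to get
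\[ p_{j-1}\ge\lambda^3p_j-2\delta q_j,\qquad q_{j-1}\le\tfrac\lambda2q_j+C_1p_j. \]
If $q_j<C_1p_j$ for some $j$, the same would hold for $j-1,\dots,j_0$, contrary to $p_{j_0}=0$.
Hence $q_{j-1}\le\lambda q_j$ for all $j>j_0$, and the decay of $q_j$ forces $q_j=0$.

So $\cE=o(1)$ on $[t_{j_0},t_j]$ for every fixed $j$.
Lemma~\ref{lem:error}, \eqref{Lbound}, Gronwall's inequality and continuity extend this to $[0,t_{j_0}]$.
Thus $\theta(0)=\theta^0+o(1)$, and $h=g+v=h_*+o(\e)$ in $X$ on $[0,t_j]$.

For $t\ge t_j$, \eqref{decay} places $h$ within $O(\e\lambda^{-2(j-j_0)})+o(\e)$ of a function whose Fourier coefficients have the moduli $\e|b^\infty_\xi|$ at the points $N\xi$.
Since $\|\cdot\|_{H^s}\le N^s\|\cdot\|_X$ and $j$ is arbitrary, the remaining bounds follow.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix $1<s'<s$.
We consider solutions $w$ of \eqref{W} whose $H^s$ distance to some finite-gap torus $\cT(w)$ tends to zero as $t\to\infty$.
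For such solutions we write $w_n\rightsquigarrow w$ if the following hold:
\begin{itemize}
\item $w_n(0)\to w(0)$ in $H^s$, and $\sup_{n}\sup_{t\ge0}\|w_n(t)\|_{H^s}<\infty$;
\item each $H^{s'}$-neighborhood of $\cT(w)$ contains $\cT(w_n)$ and $w_n(t)$ for all large $n$ and $t$.
\end{itemize}

Each application of Proposition~\ref{prop:one}, with $N$ now fixed, defines a \emph{link}.
We write $u\sim w$ if both solutions are $2\pi/N$-periodic in $x_2$ and $\lambda^j\|u(t_j)-w(t_j)\|_{H^s}\to0$.
The next lemma allows us to change the future of a solution while keeping an earlier cascade.

\begin{lem}\label{lem:lift}
There is an open $H^{s'}$-neighborhood $\mathcal O$ of $\cT'$ with the following property.
Suppose that $u\sim w$, $\cT(w)\subset\mathcal O$, and $w_n\rightsquigarrow w$, where the $w_n$ are $2\pi/N$-periodic in $x_2$.
Then for large $n$ there are solutions $u_n\sim w_n$ with $u_n\rightsquigarrow u$.
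\end{lem}

\begin{proof}
Let $\Psi$ be the flow map for the time $-\tau_0/\e$.
For $0<\kappa\le1$ put
\[ \|f\|_*:=\|(1-N^{-2}\Delta)^{s'/2}f\|+\kappa\|(1-N^{-2}\Delta)^{s/2}f\|. \]
This is an algebra norm, uniformly in $\kappa$.
So $\Psi$ is bounded in $C^2$ near $\cT'$, uniformly in $\kappa$.
Let $\mathcal Y$ be the space of sequences $(r_j)_{j\ge j_1}$ with $\lambda^j\|r_j\|_*\to0$, normed by $\sup\lambda^j\|r_j\|_*$.

We claim that there is $\delta_1>0$, independent of $\kappa$ and $j_1$, with the following property.
If a sequence with $W_{j-1}=\Psi(W_j)$ stays within $\delta_1$ of $\cT'$ in $\|\cdot\|_*$ for $j\ge j_1$, then
\begin{equation}\label{lineq}
r_{j-1}-d\Psi(W_j)r_j=f_j\qquad(j>j_1)
\end{equation}
has a linear solution operator which is uniformly bounded on $\mathcal Y$.

By perturbation, it suffices to treat $A_j=d\Psi(W_j')$, where $W'_j\in\cT'$ and $W'_{j-1}=\Psi(W'_j)+O(\delta_1)$.
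These operators commute with $P_0$.

On one dimensional functions, Birkhoff coordinates show that $d\Psi^k$ has norm $O(1+k)$ on $\cT'$.
So for a fixed large $k$ and small $\delta_1$, a product of $k$ consecutive $A_j$ has norm at most $\lambda^k/2$.
The series $r_{j-1}=\sum_{i\ge j}A_j\cdots A_{i-1}f_i$ then solves \eqref{lineq}.

On transverse functions, the argument for \eqref{step} shows that $A_j$ differs by $o(1)$ from an operator $A$ of Lemma~\ref{lem:dich}, both on $L^2$ and on $X$.
By interpolation, the estimates of that lemma hold for $A_j$ in $\|\cdot\|_*$, up to constant factors.
Write $y^{(j)},\Pi_j$ for $y,\Pi$ at $W_j'$.
We impose $y^{(j_1)}(r_{j_1})=0$ and rewrite \eqref{lineq} as
\begin{align*}
y^{(j)}(r_j)&=\Gamma^{-1}\big[y^{(j-1)}(r_{j-1}-f_j)-(y^{(j-1)}A_j-\Gamma y^{(j)})r_j\big],\\
(1-\Pi_{j-1})r_{j-1}&=(1-\Pi_{j-1})(A_jr_j+f_j).
\end{align*}
Use the equivalent norm $\sup_j\lambda^j\max\{C_2|y^{(j)}(r_j)|,\|(1-\Pi_j)r_j\|_*\}$, with $C_2$ a large multiple of $C_1$.
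The two right sides have Lipschitz constants at most $\lambda^{-2}+O(\delta C_2)$ and $\frac14+\lambda^{-1}$.
This is a contraction, which proves the claim.

Let $\mathcal O$ be the $\delta_1/3$-neighborhood of $\cT'$.
Since the $w_n$ are bounded in $H^s$, we can choose $\kappa$ so that the claim applies to $W_j=w_n(t_j)$ for large $n$ and $j_1$.
Put $v_j=(u-w)(t_j)$, and look for $u_n(t_j)=W_j+v_j+r_j$.
The equation for $r$ is \eqref{lineq} with the right side
\[ f_{n,j}+\big[\Psi(W_j+v_j+r_j)-\Psi(W_j+v_j)-d\Psi(W_j)r_j\big], \]
where $f_{n,j}=\Psi(W_j+v_j)-\Psi(W_j)-v_{j-1}$.

We have $\|f_{n,j}\|_*\lec\|v_j\|_*\min\{1,\|(w_n-w)(t_j)\|_*\}$.
Since $v\in\mathcal Y$, it follows that $f_n\to0$ in $\mathcal Y$.
The bracket vanishes at $r=0$, and its Lipschitz constant is small for large $j_1$ and small $r$.
The contraction principle gives solutions $r=r_n\to0$ in $\mathcal Y$.
Continuous dependence on bounded time intervals now yields $u_n\rightsquigarrow u$.
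\end{proof}

Call $u$ \emph{admissible} if there is a finite chain of links
\[ u=u^0\sim u^1\sim\dots\sim u^k=U\qquad(k\ge0) \]
such that $U$ is a finite-gap solution, the integers of the links satisfy $N_1|N_2|\cdots|N_k$, and $\cT(U)$ lies in the neighborhood $\mathcal O$ of every link.
Then $\cT(u)=\cT(U)$.

Suppose that $w_n\rightsquigarrow U$ and that the $w_n$ are $2\pi/N_k$-periodic in $x_2$.
Applying Lemma~\ref{lem:lift} $k$ times, we find $u_n\rightsquigarrow u$ joined to $w_n$ by the same links.
We use this in two ways.

(A) By Proposition~\ref{prop:dense}, we may take for $w_n$ finite-gap solutions on simply resonant tori.
So there are admissible $u_n\rightsquigarrow u$ with $\cT(u_n)$ simply resonant.

(B) Suppose that $\cT(u)$ is simply resonant, and let $R>0$.
Apply Theorem~\ref{thm:3W} with $\delta=1/n$.
Let $w_n$ be given by Proposition~\ref{prop:one} with the background $U$, where $N$ is a sufficiently large multiple of $N_k$, and $\e N^s$ is close to a large constant independent of $n$.
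By (iv), $w_n(0)\to U(0)$ in $H^s$, and the $w_n$ are uniformly bounded in $H^s$.
Their $H^{s'}$ distance to $\cT(U)$ is $O(\e N^{s'})$, which we make tend to zero.
Thus $w_n\rightsquigarrow U$.

Since $|a^\infty|_s=1$, the constant can be chosen so that the $H^s$ norm exceeds $R$ on the new torus $\cT'$.
Appending the link $w_n\sim U'$, we obtain admissible $u_n\rightsquigarrow u$ such that the $H^s$ norm exceeds $R$ on $\cT(u_n)$.

Now consider, for given $R$ and $T$, the property
\begin{equation}\label{large}
\inf\big\{\|f\|_{H^s}\ \big|\ f\in\cT(u)\cup u([T,\infty))\big\}>R.
\end{equation}
If $u$ has this property and $u_n\rightsquigarrow u$, then so has $u_n$ for large $n$.
This follows from continuous dependence on bounded time intervals, and from the lower semicontinuity of the $H^s$ norm on $H^{s'}$.

Let first $\phi=\phi(x_1)$.
Start with a finite-gap solution $u^{(0)}$ whose datum is within $\delta/2$ of $\phi$.
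Using (A) and then (B), we choose inductively admissible solutions $u^{(k)}$ and times $T_k$ such that
\[ \|u^{(k)}(0)-u^{(k-1)}(0)\|_{H^s}<2^{-k-1}\delta, \]
and such that $u^{(k)}$ satisfies \eqref{large} with $(R,T)=(i,T_i)$ for $1\le i\le k$.
The data converge in $H^s$ to some $u_0$ with $\|u_0-\phi\|_{H^s}<\delta$.
By continuous dependence, its solution satisfies $\|u(t)\|_{H^s}\ge i$ for all $t\ge T_i$ and all $i$.

Finally, a general $\phi$ as in the theorem has its Fourier support in $k^0+\Z k$ for some $k^0,k\in\Z^2$, $k\ne0$.
This case reduces to the previous one by a Galilean transformation and the symmetry
\[ u(t,x)\mapsto|k|\,u(|k|^2t,\,k\cdot x,\,k^\perp\cdot x), \]
both of which change the $H^s$ norm by bounded factors.
The proof of Theorem~\ref{thm:main} is complete.

\end{document}
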